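# Generalized Moonshine without Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Norton's Generalized Moonshine conjecture, first proved by Carnahan. We show that the Hauptmodul property follows from modular invariance, the absence of weight one vectors, and the fact that dimensions are non-negative integers. Beyond general orbifold theory, the proof uses only classical facts about modular functions. It does not use the no-ghost theorem, Borcherds–Kac–Moody algebras, the Cummins–Gannon theorem, or Borcherds's theorem on Monstrous Moonshine.

## 1. Introduction

Write $e(z)=e^{2\pi i z}$, and $q^r=e(r\tau)$ for $\tau$ in the upper half-plane $\mathfrak H$. The coefficient of $q^r$ in $F$ is $[q^r]F$. Let $J=q^{-1}+196884q+\cdots$.

A *Hauptmodul* is a holomorphic function on $\mathfrak H$ that induces an isomorphism from the compactification of $\Gamma\backslash\mathfrak H$ to $\mathbb P^1$, for some discrete group $\Gamma\subset PSL_2(\mathbb R)$ containing a principal congruence subgroup $\Gamma(L)$.

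Let $V$ be a holomorphic, $C_2$-cofinite vertex operator algebra of central charge 24 with character $J$, and let $G$ be a finite group of automorphisms of $V$. The main example is the moonshine module $V^\natural$ with $G$ the Monster [FLM, Do, DLM].

For each $g\in G$ there is a unique irreducible $g$-twisted module $V(g)$ [DLM]. Each $h$ commuting with $g$ has a *lift* $\tilde h\in GL(V(g))$, unique up to a scalar, satisfying $\tilde hY(v,z)\tilde h^{-1}=Y(hv,z)$. We use the convention in which $e(L_0)$ is a lift of $g$. Choose lifts arbitrarily and put
$$Z(g,h;\tau)=\operatorname{Tr}\big(\tilde h\,q^{L_0-1}\mid V(g)\big).$$

**Theorem 1 (Generalized Moonshine).** *Let $g,h\in G$ commute.*

1. *$Z(g,h;\tau)$ converges to a holomorphic function on $\mathfrak H$.*
2. *Up to a nonzero scalar, it is invariant under simultaneous conjugation of $(g,h)$.*
3. *It is a Hauptmodul if $V(g^ah^c)$ has a nonzero vector of weight less than 1 for some coprime $a,c$. Otherwise it is constant.*
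4. *For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$, the function $Z(g,h;\gamma\tau)$ is a nonzero multiple of $Z(g^ah^c,g^bh^d;\tau)$.*
5. *$Z(g,h;\tau)$ is a nonzero multiple of $J$ if and only if $g=h=1$.*

### Previous work

Norton [N] conjectured this statement and Carnahan [C3] proved it. Parts 1, 2 and 4 belong to general orbifold theory [DLM, CM]. The difficulty is part 3, which Borcherds [B1] proved for $g=1$ and Höhn [Hö] proved for $g$ in class 2A.

Carnahan's proof extends their method in four stages.

- It builds Lie algebras from the abelian intertwining algebras of [EMS], and computes their root spaces with the no-ghost theorem.
- It identifies them with the Borcherds–Kac–Moody algebras of [C2], whose construction uses [B1] and automorphic products.
- It derives twisted denominator identities from Lie algebra homology.
- It applies the genus zero criterion of [C1], which extends that of Cummins and Gannon [CG].

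The simplest proof I know of is Carnahan's later version [C4]. It simplifies the third stage using Jurisich's free Lie algebra decomposition, and keeps the other three. The recent formalization of the case $g=1$ by Popov and Rastelli [PR] also goes through the no-ghost theorem.

### What is new

We replace all four stages by the following theorem about modular functions and its elementary proof.

Let $D$ be a finite abelian group with a quadratic form $Q:D\to\mathbb Q/\mathbb Z$, and put $\langle\alpha,\beta\rangle=Q(\alpha+\beta)-Q(\alpha)-Q(\beta)$. Let $H\subset D$ be a subgroup with $Q|_H=0$ and $H^\perp=H$. Call a family $(F_\alpha)_{\alpha\in D}$ of holomorphic functions on $\mathfrak H$ *admissible* if:

- **(A)** $F_\alpha(-1/\tau)=|H|^{-1}\sum_{\beta\in D}e(-\langle\alpha,\beta\rangle)F_\beta(\tau)$.
- **(B)** $F_\alpha-\delta_{\alpha,0}\,q^{-1}$ is a series in the powers $q^r$ with $r\in Q(\alpha)+\mathbb Z$ and $r>-1$, and its coefficients are non-negative integers.
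- **(C)** $[q^0]F_\eta=0$ for all $\eta\in H$.

**Theorem 2.** *Let $(F_\alpha)$ be admissible, let $\xi_1,\xi_2\in D$, and put*
$$f=\sum_{\eta\in H}e(\langle\eta,\xi_2\rangle)\,F_{\xi_1+\eta}.$$
*If $\sum_{\eta\in H}F_{a\xi_1+c\xi_2+\eta}$ contains a negative power of $q$ for some coprime $a,c$, then $f$ is a Hauptmodul. Otherwise $f$ is constant.*

The proof occupies Sections 2–5. A generating series of Hecke transforms of $f$ has a product expansion at every cusp. A residue computation shows that each of these products has at most one factor with a pole. Liouville's theorem then forces the series to have the form $p(\Phi(p)-f)$. At each pole of $f$, setting the polar factor equal to zero shows that $f$ has expansion $\Phi$. So all poles of $f$ are simple and equivalent under its invariance group.

Section 6 deduces Theorem 1. It quotes only general orbifold theorems on which the earlier proofs also rest.

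### Sources of ideas

Equivariant Hecke operators and their exponentials appear in [B1, DMVV, Ga, T2, C1, C2]. Our first sum rule is a variant of the dimension formula of Möller and Scheithauer [MS], and we follow their method of pairing with a weight two Eisenstein series. Both sum rules are also related to the Weyl vector formulas of [B2]. Tuite [T1] and Paquette, Persson and Volpato [PPV] explained the case $g=1$ through the equivalence of polar cusps, using orbifold and string dualities. Positivity was used in [CKU] to exclude non-monstrous replicable functions.

## 2. A covariant family

In Sections 2–5 we fix the data of Theorem 2. For $x,y\in\mathbb Z^2$ put
$$\bar x=x_1\xi_1+x_2\xi_2,\qquad B(x,y)=x_1y_1Q(\xi_1)+x_2y_2Q(\xi_2)+x_2y_1\langle\xi_1,\xi_2\rangle .$$
The form $B$ is bilinear, with $B(x,x)=Q(\bar x)$ and $B(x,y)+B(y,x)=\langle\bar x,\bar y\rangle$. Define
$$Z_{x,y}=\sum_{\eta\in H}e\big(B(x,y)+\langle\eta,\bar y\rangle\big)F_{\bar x+\eta}.$$
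Then $f=Z_{\mathbf e_1,\mathbf e_2}$ for the standard basis $\mathbf e_1,\mathbf e_2$. Fix $L>0$ annihilating $D$ and all values of $Q$. The function $Z_{x,y}$ depends only on $x,y$ modulo $L$.

Integer matrices act on pairs by $(x,y)\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)=(ax+cy,\,bx+dy)$. We call a family of functions indexed by pairs *covariant* if it satisfies the identity in the next lemma.

**Lemma 3.** *$Z_{x,y}(\gamma\tau)=Z_{(x,y)\gamma}(\tau)$ for all $\gamma\in SL_2(\mathbb Z)$.*

*Proof.* It suffices to check the two standard generators. Since $Q(\bar x+\eta)=B(x,x)+\langle\eta,\bar x\rangle$, condition (B) gives $Z_{x,y}(\tau+1)=Z_{x,x+y}(\tau)$. By (A),
$$Z_{x,y}(-1/\tau)=\sum_{\beta\in D}e\big(B(x,y)-\langle\bar x,\beta\rangle\big)F_\beta(\tau)\cdot\frac1{|H|}\sum_{\eta\in H}e(\langle\eta,\bar y-\beta\rangle).$$
The last average is 1 if $\beta\in\bar y+H$ and 0 otherwise. For $\beta=\bar y+\eta$ we have $B(x,y)-\langle\bar x,\beta\rangle=B(y,-x)+\langle\eta,-\bar x\rangle$. So the sum is $Z_{y,-x}(\tau)$. ∎

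## 3. Two sum rules

Fix $x\in\mathbb Z^2$ and write $\xi=\bar x$. Let $N$ be the least positive integer with $N\xi\in H$ and $NQ(\xi)=0$. For $d,n\in\mathbb Z$ define
$$H_{d,n}=\{\eta\in H: dQ(\xi)+\langle\eta,\xi\rangle\equiv n/N \bmod 1\},$$
$$X_{d,n}=\sum_{\eta\in H_{d,n}}F_{d\xi+\eta},\qquad \mu(d,n)=[q^{dn/N}]X_{d,n}\in\mathbb Z_{\ge0}.$$
All of these depend on $x$. We record three facts.

- For fixed $d$, the sets $H_{d,n}$ with $n$ modulo $N$ partition $H$. Indeed $NQ(\xi)=0$ and $\langle\eta,N\xi\rangle=0$.
- $X_{d,n}$ depends only on $d,n$ modulo $N$. Indeed $H_{d+N,n}=H_{d,n}=H_{d,n}+N\xi$, because $\langle N\xi,\xi\rangle=2NQ(\xi)=0$.
- The exponents of $X_{d,n}$ lie in $dn/N+\mathbb Z$. Indeed $Q(d\xi+\eta)=d\,(dQ(\xi)+\langle\eta,\xi\rangle)$.

The function $F_0$ occurs in $X_{d,0}$ exactly when $-d\xi\in H_{d,0}$. This means $d\xi\in H$ and $dQ(\xi)=0$, that is, $N\mid d$. So (B) and (C) give
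$$\sum_{d\bmod N}X_{d,0}=q^{-1}+\sum_{d\bmod N}\mu(d,0)+O(q),\qquad \sum_{n\bmod N}X_{0,n}=q^{-1}+O(q).\tag{1}$$

**Lemma 4.** *We have*
$$\sum_{d,n>0}n\,\mu(d,-n)+\frac1{24}\sum_{d\bmod N}\mu(d,0)=1.\tag{2}$$
*If $\mu(d,0)=0$ for all $d$, then also*
$$\sum_{d,n>0}d\,\mu(d,-n)=1.\tag{3}$$

*Proof.* The sums are finite, since $\mu(d,-n)=0$ for $dn>N$. For $u,v$ modulo $N$ put
$$Y_{u,v}=\sum_{n\bmod N}e(vn/N)X_{u,n}.$$
This equals $Z_{ux,vx}$, so the family $(Y_{u,v})$ is covariant. Taking $\gamma=-1$ gives $Y_{-u,-v}=Y_{u,v}$, and hence $X_{-d,-n}=X_{d,n}$.

Consider the Eisenstein series
$$\mathcal G_{u,v}(\tau)=\sum_{d\equiv u\,(N)}\ \sum_{j\equiv v\,(N)}\frac1{(d\tau+j)^2},$$
where we sum over $j$ first and omit the term $d=j=0$. Then $\mathcal G_{0,0}=\frac{\pi^2}{3N^2}E_2$, with $E_2=1-24q+O(q^2)$. For $(u,v)\not\equiv(0,0)$, the definition of the Weierstrass function gives
$$\mathcal G_{u,v}-\mathcal G_{0,0}=N^{-2}\,\wp\Big(\frac{u\tau+v}N;\ \mathbb Z\tau+\mathbb Z\Big).$$
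By homogeneity of $\wp$, the weight two action of $\gamma\in SL_2(\mathbb Z)$ permutes these differences by $(u,v)\mapsto(u,v)\gamma$. Therefore
$$W=\sum_{u,v\bmod N}Y_{u,v}\,(\mathcal G_{u,v}-\mathcal G_{0,0})$$
is a weakly holomorphic modular form of weight two for $SL_2(\mathbb Z)$. The differential $W\,d\tau$ on $X(1)$ has no pole away from the cusp, so the residue theorem gives $[q^0]W=0$.

We now expand $W$. For $d>0$, apply the formula $\sum_{j\in\mathbb Z}(z+j)^{-2}=-4\pi^2\sum_{n>0}n\,e(nz)$ to each class of $j$ modulo $N$. This gives
$$\sum_{j\in\mathbb Z}\frac{Y_{d,j}}{(d\tau+j)^2}=-\frac{4\pi^2}N\sum_{n>0}n\,q^{dn/N}X_{d,-n}.$$
The terms with $d<0$ contribute the same as those with $d>0$. Also $\sum_{u,v}Y_{u,v}=N\sum_{d\bmod N}X_{d,0}$. Hence
$$W=\sum_{j\ne0}\frac{Y_{0,j}}{j^2}-\frac{8\pi^2}N\Big(\sum_{d,n>0}n\,q^{dn/N}X_{d,-n}+\frac{E_2}{24}\sum_{d\bmod N}X_{d,0}\Big).$$
The first sum has no constant term, because no $X_{0,n}$ has one, by (C). Taking constant terms, we obtain
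$$\sum_{d,n>0}n\,\mu(d,-n)+\frac1{24}[q^0]\Big(E_2\sum_{d\bmod N}X_{d,0}\Big)=0.\tag{4}$$
Together with the first expansion in (1), this proves (2).

The derivation of (4) used only the covariance of $(Y_{u,v})$ and the vanishing of the constant terms of the $X_{0,n}$. Suppose now that every $\mu(d,0)$ vanishes. We claim that the transposed array $X^*_{d,n}=X_{n,d}$ has both properties.

The second property is our hypothesis. For the first, note that
$$Y^*_{u,v}=\sum_{d\bmod N}e(vd/N)X_{d,u}=\frac1N\sum_{d,j\bmod N}e\Big(\frac{dv-ju}N\Big)Y_{d,j}.$$
This family is covariant because the determinant $dv-ju$ is $SL_2(\mathbb Z)$-invariant.

So (4) holds for $X^*$. With the second expansion in (1), it reads $\sum_{d,n>0}n\,\mu(-n,d)=1$. Since $\mu(-n,d)=\mu(n,-d)$, this is (3). ∎

**Corollary 5.** *Each $x\in\mathbb Z^2$ is of exactly one of the following two types.*

- *Regular: $\mu(d,n)=0$ whenever $d>0>n$.*
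- *Polar: $\mu(1,-1)=1$, and $\mu(d,n)=0$ for every other pair with $d>0\ge n$.*

*The vector $x$ is polar if and only if $\sum_{\eta\in H}F_{\bar x+\eta}$ contains a negative power of $q$.*

*Proof.* Suppose $x$ is not regular. The $\mu(d,n)$ are non-negative integers. So (2) forces every $\mu(d,0)$ to vanish, and forces the first sum in (2) to have a single nonzero term, $\mu(d_0,-1)=1$. Now (3) gives $d_0=1$.

The last assertion follows from $\sum_\eta F_{\bar x+\eta}=\sum_{n\in\mathbb Z}\mu(1,n)q^{n/N}$. ∎

## 4. A product formula

For $m\ge1$ define the Hecke transforms
$$Z^{(m)}_{x,y}(\tau)=\sum_{\substack{ad=m\\ a,d>0}}\ \sum_{b=0}^{d-1}Z_{dx,\;ay-bx}\Big(\frac{a\tau+b}d\Big).$$
With a formal variable $p$, put
$$\Psi_{x,y}=\exp\Big(-\sum_{m\ge1}Z^{(m)}_{x,y}\,\frac{p^m}m\Big)=\sum_{m\ge0}\psi^{(m)}_{x,y}(\tau)\,p^m .$$
Thus $\psi^{(0)}_{x,y}=1$ and $\psi^{(1)}_{x,y}=-Z_{x,y}$.

**Lemma 6.** *For each $m$, the functions $\psi^{(m)}_{x,y}$ are holomorphic on $\mathfrak H$, are $\Gamma(L)$-invariant, and form a covariant family.*

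*Proof.* Each $\psi^{(m)}$ is a universal polynomial in $Z^{(1)},\dots,Z^{(m)}$, so it suffices to treat $Z^{(m)}$. Holomorphy is clear.

For an integer matrix $M$ of determinant $m$, put $M^*=mM^{-1}$. By Lemma 3, the function $Z_{(x,y)M^*}(M\tau)$ depends only on the coset $SL_2(\mathbb Z)M$. By definition $Z^{(m)}_{x,y}$ is the sum of these functions over all cosets, with representatives $\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$.

Right multiplication by $\gamma\in SL_2(\mathbb Z)$ permutes the cosets, and $M^*=\gamma(M\gamma)^*$. This proves covariance. Invariance under $\Gamma(L)$ follows, since $Z^{(m)}_{x,y}$ depends only on $x,y$ modulo $L$. ∎

**Lemma 7.** *Let $N$ and $\mu$ be attached to $x$ as in Section 3, and put $t=q^{1/N}$. For every $y$ there are roots of unity $\epsilon_{d,n,i}$ such that, in $\mathbb C((t))[[p]]$,*
$$\Psi_{x,y}=\prod_{d>0}\ \prod_{n\in\mathbb Z}\ \prod_{i=1}^{\mu(d,n)}\big(1-\epsilon_{d,n,i}\,p^dt^n\big).$$

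The point is that $y$ affects only the roots of unity, and not the number of factors.

*Proof.* Put $\epsilon(d,\eta)=e\big(dB(x,y)+\langle\eta,\bar y\rangle\big)$. If $\eta\in H_{d,n_0}$, the coefficient of $F_{d\bar x+\eta}$ in $Z_{dx,\,ay-bx}$ is $\epsilon(d,\eta)^a\,e(-bn_0/N)$. So a monomial $q^r$ of $F_{d\bar x+\eta}$ contributes to $Z^{(ad)}_{x,y}$ the amount
$$\epsilon(d,\eta)^a\,q^{ar/d}\sum_{b=0}^{d-1}e\Big(b\Big(\frac rd-\frac{n_0}N\Big)\Big).$$
Recall that $r-dn_0/N\in\mathbb Z$. Hence the inner sum is $d$ if $r=dn/N$ for some $n\equiv n_0\pmod N$, and is 0 otherwise. Therefore
$$\sum_{m\ge1}Z^{(m)}_{x,y}\frac{p^m}m=\sum_{d>0}\sum_{n\in\mathbb Z}\sum_{\eta\in H_{d,n}}\big([q^{dn/N}]F_{d\bar x+\eta}\big)\sum_{a\ge1}\frac{(\epsilon(d,\eta)\,p^dt^n)^a}a .$$
For fixed $(d,n)$, the coefficients $[q^{dn/N}]F_{d\bar x+\eta}$ are non-negative integers with sum $\mu(d,n)$. Negating and exponentiating gives the lemma. ∎

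## 5. Proof of Theorem 2

For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$, write $(x,y)=(\mathbf e_1,\mathbf e_2)\gamma$, so that $\bar x=a\xi_1+c\xi_2$. Call $\gamma$ regular or polar according to the type of $x$. By Lemma 6,
$$\psi^{(m)}_{\mathbf e_1,\mathbf e_2}(\gamma\tau)=\psi^{(m)}_{x,y}(\tau).$$
So $\Psi_{x,y}$ records the expansions of the functions $\psi^{(m)}_{\mathbf e_1,\mathbf e_2}$ at the cusp $\gamma\infty$.

**Step 1: all coefficients but one are constant.** Combine Corollary 5 with Lemma 7. If $\gamma$ is regular, then $\Psi_{x,y}\in\mathbb C[[p,t]]$. If $\gamma$ is polar, then
$$\Psi_{x,y}=(1-\epsilon\,p\,t^{-1})(1+p\,t\,R)\tag{5}$$
for a root of unity $\epsilon$ and some $R\in\mathbb C[[p,t]]$. In this case $\Psi_{x,y}+\epsilon pt^{-1}\in\mathbb C[[p,t]]$.

In both cases, a negative power of $t$ can occur only in the coefficient of $p^1$. So for $m\ne1$ the function $\psi^{(m)}_{\mathbf e_1,\mathbf e_2}$ is holomorphic on the compact curve $X(L)$, and therefore equals a constant $\kappa_m$. Put
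$$\Phi(p)=p^{-1}+\sum_{m\ge2}\kappa_m\,p^{m-1}.$$
This series does not depend on $\gamma$, and for every $\gamma$ we have
$$\Psi_{x,y}=p\,\big(\Phi(p)-f(\gamma\tau)\big).\tag{6}$$

If every $\gamma$ is regular, the same argument applies to $m=1$, and $f$ is constant. By the last assertion of Corollary 5, it remains to show that $f$ is a Hauptmodul when some $\gamma$ is polar.

**Step 2: $f$ has the same expansion at all its poles.** Let $\gamma$ be polar. The substitution $p=\epsilon^{-1}t$ is a ring homomorphism $\mathbb C[[p,t]][t^{-1}]\to\mathbb C((t))$. By (5) it sends $\Psi_{x,y}$ to zero. So (6) gives
$$f(\gamma\tau)=\Phi(\epsilon^{-1}q^{1/N}).$$
In particular $\Phi$ converges for $0<|p|<1$, and $f$ has a pole at $\gamma\infty$.

Write $\epsilon=e(\theta)$ with $\theta\in\mathbb Q$, and define $\phi_\gamma\in PSL_2(\mathbb R)$ by $\phi_\gamma(\sigma)=\gamma\big(N(\sigma+\theta)\big)$. Then
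$$\phi_\gamma(\infty)=\gamma\infty,\qquad f(\phi_\gamma\sigma)=\Phi(e(\sigma)).\tag{7}$$

**Step 3: $f$ has degree one.** Let $\Gamma=\{\delta\in PSL_2(\mathbb R):f\circ\delta=f\}$. This group is discrete. Indeed, the fibres of the nonconstant function $f$ are discrete. So a sequence in $\Gamma$ tending to the identity eventually fixes two given points of $\mathfrak H$, and hence is eventually the identity.

The group $\Gamma$ contains the image of $\Gamma(L)$, which has finite covolume and therefore finite index in $\Gamma$. Thus $\Gamma$ has cusp set $\mathbb P^1(\mathbb Q)$, and $f$ is a meromorphic function on the compactification of $\Gamma\backslash\mathfrak H$. Its poles are the images of the cusps $\gamma\infty$ with $\gamma$ polar.

If $\gamma$ and $\gamma'$ are polar, then (7) shows that $\phi_{\gamma'}\phi_\gamma^{-1}$ lies in $\Gamma$ and sends $\gamma\infty$ to $\gamma'\infty$. So $f$ has exactly one pole on the quotient.

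The translations preserving $\Phi(e(\sigma))=e(-\sigma)+\cdots$ are exactly the integer translations. So $e(\sigma)$ is a local coordinate at this pole, and the pole is simple. Hence $f$ is a map of degree one to $\mathbb P^1$, that is, a Hauptmodul. ∎

## 6. Proof of Theorem 1

Fix commuting $g,h\in G$, and put $A=\langle g,h\rangle$ and $U=V^A$. Since the character of $V$ is $J$, there are no negative weights, $V_0=\mathbb C\mathbf 1$ and $V_1=0$. For $k\in A$, write
$$J_k(\tau)=\operatorname{Tr}(k\,q^{L_0-1}\mid V),\qquad \operatorname{ch}_k(\tau)=\operatorname{Tr}(q^{L_0-1}\mid V(k)).$$

### The results we quote

The following facts hold for every holomorphic, $C_2$-cofinite vertex operator algebra of CFT type. We state them for central charge 24. They carry no genus zero information: they apply equally to $V^\natural\otimes V^\natural$, whose character is $J^2$.

**(O1) Twisted modular invariance** [DLM, Theorems 8.1, 10.1, 10.3; CM]. Let $v\in U$ have weight $w$ in Zhu's grading, and let $o(v)$ be its zero mode. For $k,l\in A$, the trace $Z(v;k,l;\tau)=\operatorname{Tr}(o(v)\,\tilde l\,q^{L_0-1}\mid V(k))$ converges to a holomorphic function on $\mathfrak H$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$,
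$$Z(v;k,l;\gamma\tau)=\lambda\,(c\tau+d)^w\,Z(v;k^al^c,k^bl^d;\tau),$$
where $\lambda\ne0$ is independent of $v$ and $\tau$.

**(O2) Regularity** [Mi, CM]. The algebra $U$ is simple, rational, $C_2$-cofinite, self-dual and of CFT type.

**(O3) Irreducible modules** [MT; DRX, Theorems 3.1–3.3 and the remark following them]. The lifts of the elements of $A$ to $V(k)$ define a twisted group algebra $\mathcal A_k$, which is semisimple of dimension $|A|$. There is a decomposition $V(k)=\bigoplus_P P\otimes M_{k,P}$ over all simple $\mathcal A_k$-modules $P$. As $k$ and $P$ vary, the $M_{k,P}$ list the irreducible $U$-modules without repetition.

**(O4) The theorems of Zhu and Huang** [Z; Hu; DLM, Theorem 11.3], applied to $U$.

- The trace functions $(v,\tau)\mapsto\operatorname{Tr}(o(v)q^{L_0-1}\mid M)$ of the irreducible $U$-modules $M$ are linearly independent and transform under a representation of $SL_2(\mathbb Z)$.
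- The matrix $T$ of $\tau\mapsto\tau+1$ is diagonal with entries $e(\rho_M)$, where $\rho_M\in\mathbb Q$ is the lowest weight of $M$.
- The matrix $S$ of $\tau\mapsto-1/\tau$ is symmetric, and $S^2$ sends each module to its contragredient.
- (Verlinde formula.) For each irreducible $M_0$ we have $S_{U,M_0}\neq0$, and $M\mapsto S_{M,M_0}/S_{U,M_0}$ is a character of the fusion ring.

### The characters of $U$ are admissible

The next proposition adapts the argument of [EMS] for cyclic groups. Compare [DRX], and [DNR, Section 8] for groups with two generators. We include a proof because positivity of the twisted weights is usually assumed, and for $V^\natural$ it is usually deduced from [B1].

**Proposition 8.** *The characters $F_\alpha$ of the irreducible $U$-modules $M^\alpha$ form an admissible family for a suitable triple $(D,Q,H)$. There is a surjective homomorphism $\nu:D\to A$ with kernel $H$ such that $V(k)=\bigoplus_{\nu(\alpha)=k}M^\alpha$. If $\nu(\xi_1)=g$ and $\nu(\xi_2)=h$, then $Z(g,h;\tau)$ is a nonzero multiple of $\sum_{\eta\in H}e(\langle\eta,\xi_2\rangle)F_{\xi_1+\eta}$.*

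*Proof.* **(a) Part of the $S$-matrix.** By (O1),
$$Z(v;1,k;-1/\tau)=\lambda_k\,\tau^w\,Z(v;k,1;\tau),$$
where the lifts are $k$ and the identity. In particular $J_k(i/s)=\lambda_k\operatorname{ch}_k(is)$ for $s>0$. We have $\operatorname{ch}_k(is)>0$, and $J_k(i/s)\sim e^{2\pi/s}$ as $s\to0$. So $\lambda_k>0$.

For a character $\chi$ of $A$, let $V^\chi=M_{1,\chi}$ be the $\chi$-eigenspace of $V$. Its trace function is $|A|^{-1}\sum_k\overline{\chi(k)}\,Z(v;1,k;\tau)$. By (O3) and linear independence,
$$S_{V^\chi,\,M_{k,P}}=\overline{\chi(k)}\,\lambda_k\,\frac{\dim P}{|A|}.\tag{8}$$
Since $S$ is symmetric and $\sum_P(\dim P)^2=|A|$, we get
$$\delta_{\chi,1}=(S^2)_{V^\chi,U}=\frac1{|A|}\sum_{k\in A}\overline{\chi(k)}\,\lambda_k^2$$
for every $\chi$. Thus $\lambda_k^2=1$, and so $\lambda_k=1$ for all $k$.

**(b) The fusion ring is a group ring.** Define an additive map $\nu$ from the fusion ring to $\mathbb Z[A]$ by $\nu(M_{k,P})=(\dim P)\,k$. By (8) and the Verlinde formula, its composite with every $\bar\chi$ is multiplicative. So $\nu$ is a ring homomorphism. Hence, if $\dim P=\dim P'=1$, then $M_{k,P}\boxtimes M_{k',P'}$ is a single irreducible module $M_{kk',P''}$ with $\dim P''=1$.

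A twisted group algebra of an abelian group is commutative if and only if it has a one-dimensional module. So the set of $k$ for which $\mathcal A_k$ is commutative is closed under products. This set contains $g$, because on $V(g)$ the lift $e(L_0)$ of $g$ commutes with the lift of $h$. By symmetry it contains $h$, so it is all of $A$.

Thus every $P$ is one-dimensional. The irreducible $U$-modules form a finite abelian group $D$ under fusion, with inverses given by contragredients. The map $\nu:D\to A$ is a surjective homomorphism. Its kernel $H=\{V^\chi\}$ has order $|A|$.

**(c) Condition (A).** Let $Q(\alpha)$ be the lowest weight of $M^\alpha$ modulo 1, and put $\sigma(\alpha,\beta)=|A|\,S_{\alpha,\beta}$. By (8), $\sigma(0,\beta)=1$. By the Verlinde formula, $\sigma$ is then a symmetric bicharacter.

It follows that the $(\alpha,\beta)$ entry of $STS$ depends only on $\alpha+\beta$. But $STS=T^{-1}ST^{-1}$. Comparing the entries $(\alpha,\beta)$ and $(\alpha+\beta,0)$ of the right side gives
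$$e(-Q(\alpha)-Q(\beta))\,\sigma(\alpha,\beta)=e(-Q(\alpha+\beta)).$$
That is, $\sigma(\alpha,\beta)=e(-\langle\alpha,\beta\rangle)$, which proves (A).

It also shows that $\langle\ ,\ \rangle$ is bilinear. Contragredient modules have equal weights, so $Q(-\alpha)=Q(\alpha)$, and $Q$ is a quadratic form. We have $Q|_H=0$ because $V$ has integral weights. Equation (8) now reads
$$e(\langle\eta,\alpha\rangle)=\chi(\nu(\alpha))\qquad\text{when } M^\eta=V^\chi.\tag{9}$$
Hence $H^\perp=\ker\nu=H$.

**(d) Conditions (B) and (C).** Since $V_0=\mathbb C\mathbf 1$ and $V_1=0$, we need only show that all weights of $V(k)$ are positive when $k\ne1$. Using $\lambda_k=1$ and taking real parts, we have
$$J(is)-\operatorname{ch}_k(is)=J(i/s)-J_k(i/s)=\sum_n\big(\dim V_n-\operatorname{Re}\operatorname{Tr}(k\mid V_n)\big)\,e^{-2\pi(n-1)/s}.$$
Every term on the right is non-negative. As $k\neq1$, at least one term has a positive limit as $s\to\infty$. Since $J(is)=e^{2\pi s}+o(1)$, we get $\operatorname{ch}_k(is)<e^{2\pi s}$ for large $s$. So $V(k)$ has no nonzero vector of weight at most 0.

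**(e) The trace function.** Let $\tilde h$ act on $V(g)=\bigoplus_{\eta\in H}M^{\xi_1+\eta}$ by the scalar $e(\langle\eta,\xi_2\rangle)$ on $M^{\xi_1+\eta}$. Let $v\in M^{\eta'}\subset V$. By the fusion rules, the modes of $v$ map $M^{\xi_1+\eta}$ into $M^{\xi_1+\eta+\eta'}$. So by (9),
$$\tilde h\,Y(v,z)\,\tilde h^{-1}=e(\langle\eta',\xi_2\rangle)\,Y(v,z)=Y(hv,z).$$
Thus $\tilde h$ is a lift of $h$, and its graded trace is the stated sum. ∎

### Conclusion

Parts 1 and 4 of Theorem 1 are (O1) with $v=\mathbf 1$.

For part 2, let $k\in G$. The space $V(g)$ with the action $v\mapsto Y(k^{-1}v,z)$ is an irreducible $kgk^{-1}$-twisted module. It has the same operator $L_0$, and $\tilde h$ acts on it as a lift of $khk^{-1}$. Uniqueness of the twisted module gives the claim.

Part 3 follows from Proposition 8 and Theorem 2, since $\sum_{\eta\in H}F_{a\xi_1+c\xi_2+\eta}$ is the character of $V(g^ah^c)$.

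For part 5, suppose $Z(g,h;\tau)$ is a nonzero multiple of $J$. Then $V(g)$ has a nonzero vector of weight 0, so $g=1$ by (d). Comparing leading coefficients gives $J_h=J$. Thus the finite order map $h$ has trace $\dim V_n$ on every $V_n$, and so $h=1$. The converse is clear. ∎

**Remark.** For $g=1$, take $\xi_1=0$ and $\gamma=1$. Then (6) is Borcherds's twisted denominator identity for $J_h$. So the argument also reproves that identity and the genus zero property in Monstrous Moonshine. It does not match the functions $J_h$ with the entries of the Conway–Norton table, which Theorem 1 does not require.
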